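\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\title{Steady states of ASEP with a general reservoir and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the asymmetric simple exclusion process on the half-line, fed by a general finite-state reservoir, throughout the low-density phase. For the exactly solvable reservoirs the steady state in this phase is a Bernoulli measure. We show that this behavior is not universal, and we identify what replaces it. The macroscopic fluctuations are Brownian, with a variance that differs from the Bernoulli variance by a factor $\kappa$. At distance $n$ from the boundary, on the scale $n^{2/3}$, the steady state converges to the KPZ fixed point started from a Brownian motion with relative variance $\kappa$. If $\kappa\neq1$, the density profile has a power-law tail: the excess mass on the first $n$ sites is asymptotic to a nonzero multiple of $n^{1/3}$. Almost every reservoir with at least two internal states has $\kappa\ne1$ when it is run slowly enough.
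\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

This paper concerns the steady state of the asymmetric simple exclusion process (ASEP) on the half-line. A configuration is a sequence $\eta\in\{0,1\}^{\{1,2,\dots\}}$. Particles jump to empty neighboring sites, at rate $1$ to the right and at rate $q\in[0,1)$ to the left. The system is fed by a \emph{reservoir} with a finite set $S$ of internal states $\sigma$: the pair $(\sigma,\eta(1))$ jumps from $(\sigma,a)$ to $(\sigma',a')$ at an arbitrary rate $R(\sigma,a;\sigma',a')\geq0$. The first few sites may be counted as part of the internal state, so this covers every finite-range boundary mechanism. We do not assume any monotonicity.

When $S$ is a single point the model is exactly solvable \cite{Li,DEHP}, and steady states can be expressed through weighted Motzkin paths \cite{BLD}. Bryc, Kuznetsov and Weso{\l}owski \cite{BKW} showed that near an endpoint these paths converge to the Markov processes that describe stationary measures of the KPZ equation and the KPZ fixed point on the half-line; for these measures see \cite{BC,DZ}. Much of the interest in such formulas comes from the hope that they also describe systems that cannot be solved.

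In the low-density phase the solvable answer is simple. On the half-line the steady state is a Bernoulli measure of some density $\rho<1/2$. On a long interval its fluctuations are Brownian with variance $\rho(1-\rho)$ \cite{DEL,BW}, and the boundary corrections decay exponentially \cite{DEHP,SY}. We prove that, for a general reservoir, both the value of the variance and the exponential decay can fail. In their place the KPZ fixed point, which normally describes evolution in time, appears in the steady state itself, with the distance from the boundary in the role of time.

We write
\[
H_\eta(x)=\sum_{y=1}^x\eta(y),\qquad j(\la)=(1-q)\la(1-\la),\qquad J_*=j(1/2).
\]
Let $b(t)$ be the net number of particles injected by the reservoir during $(0,t]$. The \emph{current} of a stationary measure is the mean of $b(1)$.

\begin{assumption}\label{A}
We assume the following.
\begin{enumerate}
\item[($A_1$)] Draw an arrow $\sigma\to\sigma'$ if $R(\sigma,0;\sigma',0)+R(\sigma,0;\sigma',1)>0$. Then some state $\sigma_*$ can be reached from every state.
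\item[($A_2$)] Every stationary measure has current less than $J_*$.
\end{enumerate}
\end{assumption}

Condition ($A_2$) is our definition of the low-density phase: the reservoir cannot sustain the maximal current. For Liggett's reservoir of density $\la$ it amounts to $\la<1/2$ \cite{Li}. Below, $B$ is a standard two-sided Brownian motion and $\Rightarrow$ denotes convergence in law, uniformly on compact sets. Functions of $x$ are extended to real $x$ by linear interpolation.

Our first result constructs the steady state.

\begin{theorem}\label{T1}
Under Assumption \ref{A} there is a stationary measure $\mu$ to which the process converges from every initial state with $\limsup_{x\to\infty}H_\eta(x)/x<1/2$. If $J$ is the current of $\mu$, then in the stationary process the limit $D=\lim_{t\to\infty}t^{-1}\operatorname{Var}b(t)$ exists, and
\[
n^{-1/2}\bigl(b(nt)-Jnt\bigr)\Rightarrow\sqrt D\,B(t).
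\]
\end{theorem}

In the next three theorems we suppose that Assumption \ref{A} holds and that $J>0$. Define $\rho\in(0,1/2)$ by $j(\rho)=J$, and put
\begin{equation}\label{kappa}
\chi=\rho(1-\rho),\qquad v=j'(\rho)=(1-q)(1-2\rho),\qquad \kappa=\frac{D}{\chi v}=\frac{D}{J(1-2\rho)}.
\end{equation}

\begin{theorem}\label{T2}
Under $\mu$ we have $H_\eta(x)/x\to\rho$ almost surely, and
\[
n^{-1/2}\bigl(H_\eta(nx)-\rho nx\bigr)\Rightarrow\sqrt{\kappa\chi}\,B(x),\qquad x\ge0.
\]
\end{theorem}

A Bernoulli steady state therefore has $\kappa=1$. Our main result describes $\mu$ on a finer scale. In the stationary process let
\begin{equation}\label{h}
h(t,x)=H_{\eta_t}(x)-\rho x-\bigl(b(t)-Jt\bigr)
\end{equation}
be the centered height function. For real $n\geq 1$ set
\begin{equation}\label{scales}
t_n=\frac nv,\qquad \alpha_n=\Bigl(\frac{\chi^2n}{1-2\rho}\Bigr)^{1/3},\qquad \ell_n=\frac{2\alpha_n^2}{\chi}.
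\end{equation}
Let $\cL$ be the directed landscape \cite{DOV}, independent of $B$. The KPZ fixed point \cite{MQR} at time $1$, started from $\sqrt{2\kappa}\,B$, is
\[
\fh_\kappa(y)=\sup_{z\in\RR}\bigl[\sqrt{2\kappa}\,B(z)+\cL(z,0;y,1)\bigr].
\]

\begin{theorem}\label{T3}
As $n\to\infty$,
\[
\alpha_n^{-1}h(t_n,n+\ell_ny)\Rightarrow\fh_\kappa(y),
\]
and all joint moments converge. In particular, under $\mu$,
\[
\alpha_n^{-1}\bigl(H_\eta(n+\ell_ny)-H_\eta(n)-\rho\ell_ny\bigr)\Rightarrow\fh_\kappa(y)-\fh_\kappa(0).
\]
\end{theorem}

For every $\kappa$, the process $\fh_\kappa$ looks locally like $\sqrt2B$ \cite{SV}. So $n^{2/3}$ is the length on which the steady state crosses over from the Bernoulli variance $\chi$ to the variance $\kappa\chi$. The one-point laws of $\fh_\kappa$ were found by Chhita, Ferrari and Spohn \cite{CFS} for TASEP on $\ZZ$ with homogeneous random initial data. Their means determine the density profile.

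\begin{theorem}\label{T4}
Let $m(\kappa)=\EE\,\fh_\kappa(0)$. Then
\begin{equation}\label{profile}
\lim_{n\to\infty}n^{-1/3}\sum_{x=1}^n\bigl(\mu(\eta(x)=1)-\rho\bigr)=\Bigl(\frac{\chi^2}{1-2\rho}\Bigr)^{1/3}m(\kappa).
\end{equation}
Moreover $m(\kappa)<0$ for $\kappa<1$, $m(1)=0$, and $m(\kappa)>0$ for $\kappa>1$.
\end{theorem}

Thus, unless $\kappa=1$, the density approaches $\rho$ like $x^{-2/3}$ in the summed sense, and the boundary layer carries infinite mass.

Our last result shows that $\kappa\ne1$ does occur, and is the rule for slow reservoirs. Given rates $R$ satisfying ($A_1$), consider the \emph{free reservoir}. This is the Markov chain on $S$ that jumps from $\sigma$ to $\sigma'$ and emits $a$ particles at rate $R(\sigma,0;\sigma',a)$. Let $\bar J$ and $\bar D$ be the long-time mean and variance, per unit time, of the number of emitted particles.

\begin{theorem}\label{T5}
Suppose that $R$ satisfies $(A_1)$ and that $\bar J>0$. For small $\eps>0$ the reservoir with rates $\eps R$ satisfies Assumption \ref{A} and has positive current. Its parameter \eqref{kappa} satisfies
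\[
\lim_{\eps\to0}\kappa_\eps=\bar D/\bar J.
\]
\end{theorem}

For example, if an injection requires $k$ successive steps of equal rate, then $\bar D/\bar J=1/k$. Already two-step injection produces the power law \eqref{profile}. Sums and mixtures of exponential waiting times give all values in $(0,\infty)$. For fixed $S$ the ratio $\bar D/\bar J$ is a rational function of the rates. If $|S|\geq2$ it is not identically $1$, by the first example, so it equals $1$ only on a set of Lebesgue measure zero.

We do not treat the boundary of the low-density phase or finite intervals, and we do not prove a pointwise version of \eqref{profile}.

The closest earlier work on the model is that of Sonigo \cite{So}, who proved a law of large numbers for the number of injected particles in TASEP with a finite-range boundary mechanism. Gaussian fluctuations in the pinned phase of half-space polymer models were obtained by Ginsburg \cite{Gi}. Our proofs use two deep results on ASEP on $\ZZ$: the tail bounds of Landon and Sosoe \cite{LS} and the convergence to the KPZ fixed point proved by Aggarwal, Corwin and Hegde \cite{ACH}. The transport of fluctuations along characteristics goes back to Ferrari and Fontes \cite{FF}. From Bal\'azs and Sepp\"al\"ainen \cite{BS} we borrow the comparison with densities $\rho\pm cn^{-1/3}$ and the control of second class particles by a blocking measure.

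In Section \ref{sec:bdry} we show that the boundary forgets its past, and we prove Theorem \ref{T1}. Section \ref{sec:limits} carries the fluctuations of the current into the bulk and proves Theorems \ref{T2}--\ref{T4}. Theorem \ref{T5} is proved in Section \ref{sec:slow}. Section \ref{sec:aux} collects the facts about the bulk dynamics that are used throughout; it does not depend on the other proofs.

\section{A limit theorem for the current at the boundary}\label{sec:bdry}

\subsection{Graphical construction}
We build all processes from one family of independent Poisson clocks on the time axis $\RR$. Every bond $(x,x+1)$, $x\in\ZZ$, has a right clock of rate $1$ and a left clock of rate $q$. We call these the bulk clocks. Every reservoir transition has its own clock, which acts only if $(\sigma,\eta(1))$ is the starting point of that transition. Let $\Lambda$ be the total rate of the reservoir clocks. We write $\omega=(\sigma,\eta)$, and $\omega^{(r)}$ is the process started at time $r$ from $\sigma_*$ and the empty configuration.

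The height function of a half-line process is $N(t,x)=b(t)-H_{\eta_t}(x)$ for $x\geq0$. For $x\ge1$ it changes only when a clock on $(x,x+1)$ rings. The right and left clocks act by
\begin{equation}\label{update}
N(x)\leftarrow\min\{N(x-1),N(x+1)+1\},\qquad N(x)\leftarrow\max\{N(x-1)-1,N(x+1)\},
\end{equation}
respectively. The same rules define ASEP height functions on $\ZZ$, with $\eta(x)=N(x-1)-N(x)$.

For $\la\in(0,1)$ let $\eta^\la$ be the stationary ASEP on $\ZZ$ started from $\eta^\la(x)=\mathbf 1\{U_x\le\la\}$. Here the $U_x$ are uniform on $[0,1]$ and independent of each other and of everything else. Its height function $N^\la$ is normalized by $N^\la(0,0)=0$.

We write $X=O_*(r)$ if $\|X\|_p\leq C_pr$ for every $p<\infty$. Constants may depend on $q$ and on the reservoir, but not on the initial state or on the time.

\subsection{Two a priori bounds}

\begin{lemma}\label{L:cur}
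There is $\gamma\in(0,J_*/7]$ such that, uniformly in the initial state and in $t\geq0$,
\[
\sup_{r\geq0}\bigl[b(r)-(J_*-6\gamma)r\bigr]=O_*(1),\qquad
\sup_{0\le r\le t}\bigl[b(t)-b(r)-(J_*-6\gamma)(t-r)\bigr]=O_*(1).
\]
\end{lemma}

\begin{proof}
The current of a stationary measure is the integral of a continuous function, the net injection rate. By compactness and ($A_2$), we can choose $\gamma\in(0,J_*/7]$ so that all stationary currents are at most $J_*-7\gamma$.

The quantity $\EE_\omega b(L)/L$ is the integral of the same function against the time average of the law of the process. As $L\to\infty$, all limit points of such averages are stationary, even if $\omega$ varies with $L$. Hence we can fix $L$ with $\sup_\omega\EE_\omega b(L)\leq(J_*-13\gamma/2)L$.

Since $|b(L)|$ is at most the number of reservoir rings, a Taylor expansion gives $\sup_\omega\EE_\omega e^{\theta(b(L)-(J_*-6\gamma)L)}<1$ for a small $\theta>0$. By the Markov property,
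\[
\sup_\omega\EE_\omega e^{\theta(b(t)-(J_*-6\gamma)t)}\leq Ce^{-ct}.
\]
Both claims follow by a union bound over unit intervals of $r$, on each of which the oscillation of $b$ is bounded by a Poisson variable.
\end{proof}

Fix $1/2=\theta_0<\theta_1<\theta_2<\theta_3<1$ with $j(\theta_3)\geq J_*-\gamma/2$, and measure the congestion of a configuration by
\[
Y_i(\eta)=\sup_{x\geq0}\bigl[H_\eta(x)-\theta_ix\bigr].
\]

We also need the \emph{saturated process} $\xi$. It starts from $\eta_0$ with site $1$ filled, follows the bulk clocks, and has site $1$ refilled whenever it is vacated. It ignores the reservoir clocks, and $\eta_t\leq\xi_t$ at all times. Let $c(t)$ be the number of refills in $(0,t]$.

\begin{lemma}\label{L:jam}
Uniformly in the initial state, the following hold.
\begin{enumerate}
\item[(a)] For $i=0,1$ and each $t\geq0$ we have $Y_{i+1}(\eta_t)\leq(Y_i(\eta_0)-\gamma t)_++O_*(1)$.
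\item[(b)] There is $K=O_*(1)$, independent of the reservoir clocks, such that
\[
(J_*-\gamma)t-Y_2(\eta_0)-K\leq c(t)\leq 2t+K\qquad\text{for all }t\geq0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\la\in(\theta_i,\theta_{i+1})$ and put $d=N-N^\la$. By \eqref{bern-max} and Lemma \ref{L:cur} there are nonnegative $K_1,K_2=O_*(1)$ with
\[
d(0,x)\geq-Y_i(\eta_0)-K_1\quad(x\geq0),\qquad d(t,0)-d(r,0)\leq K_2-\gamma(t-r)\quad(0\leq r\leq t).
\]
Lemma \ref{L:comp} gives $d(t,x)\geq\min\{-Y_i(\eta_0)-K_1,\ \min_{r\leq t}d(r,0)\}$. Since $d(0,0)=0$, it follows that
\[
H_{\eta_t}(x)-H_{\eta^\la_t}(x)=d(t,0)-d(t,x)\leq(Y_i(\eta_0)-\gamma t)_++K_1+K_2 .
\]
It remains to note that $Y_{i+1}(\eta^\la_t)=O_*(1)$.

(b) Fix $\la\in(\theta_2,\theta_3)$. At time $0$ the height function $c(t)-H_{\xi_t}(x)$ is at least $N^\la-Y_2(\eta_0)-O_*(1)$. By the second part of Lemma \ref{L:comp}, this inequality persists. Take $x=0$ and use \eqref{bern-max} to get the lower bound. The upper bound holds because $c$ increases only at rings of one clock of rate $1$.
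\end{proof}

\subsection{Loss of memory}
We describe a pattern of reservoir rings that resets the boundary. By ($A_1$) there is a spanning tree on $S$ directed towards $\sigma_*$. For each $\sigma\neq\sigma_*$ choose a clock of positive rate that takes $(\sigma,0)$ to a pair whose internal state is the parent of $\sigma$. List these clocks as $e_1,\dots,e_k$, where $k=|S|-1$, in order of decreasing depth. If they ring in this order, and site $1$ is empty just before each ring, then the final internal state is $\sigma_*$.

Let $G=5/\gamma$, $T\geq1$ and $\bar T=G^{k+1}T$. Let $W$ be the event that there are exactly $k$ reservoir rings in $(0,\bar T]$, and that the $i$-th of them is a ring of $e_i$ at a time $u_i\in[G^iT,2G^iT]$. Put $u_0=0$. Clearly $\PP(W)>0$.

\begin{lemma}\label{L:trial}
There is $T_0$ with the following property. If $T\geq T_0$ and $Y_2(\eta_0)\leq T/2$, then there are decreasing events $E(L)\subset W$, for $2\bar T\leq L\leq\infty$, such that $E(L)$ is determined by the initial state and the clocks in $(0,L]$, and:
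\begin{enumerate}
\item[(i)] $\PP(E(\infty)\mid W)\geq3/4$;
\item[(ii)] $\PP(E(L)\setminus E(\infty))\leq C_pL^{-p}$ for every $p$, with $C_p$ independent of $T$;
\item[(iii)] on $E(\infty)$, for all $t\geq\bar T$, the states $\omega_t$ and $\omega_t^{(\bar T)}$ have the same internal state and agree on $[1,\gamma t/2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work on $W$. Let $\eta^\circ$ and $b^\circ$ be the configuration and the injection count of $\omega^{(\bar T)}$, both extended by zero to times before $\bar T$.

We use the marked discrepancies of Section \ref{sec:marks} for the pair $\eta^\circ\leq\xi$. For $i=0,\dots,k$, \emph{stage $i$} begins at time $u_i$. At that time we label the particles of $\xi$ by $1,2,\dots$ from left to right, and mark the labels $\geq1$. At a later time $t$, the leftmost label present in stage $i$ is $1-\Gamma_i(t)$, where
\[
\Gamma_i(t)=c(t)-c(u_i)-b^\circ(t).
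\]
Let $E(L)$ be the event that $W$ occurs and that the following conditions hold for $t\leq L$.
\begin{enumerate}
\item[(1)] $(J_*-2\gamma)t-T\leq c(t)\leq3t+T$ for $t\geq0$.
\item[(2)] $b^\circ(t)\leq(J_*-5\gamma)(t-\bar T)+T$ for $t\geq\bar T$.
\item[(3)] For $1\leq i\leq k$, no label $\leq1-\gamma u_i$ of stage $i-1$ is marked at time $u_i$.
\item[(4)] For $t\geq\bar T$, no label $\leq1-\gamma t/2$ of stage $k$ is marked at time $t$.
\end{enumerate}

Given $W$, conditions (1) and (2) fail with probability at most $C/T$, by Lemmas \ref{L:jam}(b) and \ref{L:cur}. Here we use that $b^\circ$ is independent of $W$. Conditions (3) and (4) fail with probability at most $Ce^{-cT}$, by Lemma \ref{L:marks} and a sum over unit time intervals. This proves (i).

The slopes in (1) and (2) leave a margin of at least $\gamma$ over those in Lemmas \ref{L:jam}(b) and \ref{L:cur}. A violation of (1) or (2) after time $L\geq2\bar T$ therefore forces an $O_*(1)$ variable to exceed $\gamma L/2$. A violation of (4) after time $L$ has probability at most $Ce^{-cL}$. This proves (ii).

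Now suppose that $E(\infty)$ occurs. For $1\le i\le k$ we have $\eta_{u_{i-1}}\leq\xi_{u_{i-1}}$, and there is no reservoir ring in $(u_{i-1},u_i)$. So on this interval all particles of $\eta$ sit on marked labels of stage $i-1$. Since $u_{i-1}\leq2u_i/G$ and $T\leq u_i/G$, condition (1) gives
\[
\Gamma_{i-1}(u_i)\geq(J_*-2\gamma)u_i-3u_{i-1}-2T\geq(5\gamma-8/G)u_i\geq\gamma u_i .
\]
By (3), the label at site $1$ is unmarked. Hence site $1$ is empty in $\eta$ just before each $u_i$, and $\sigma_{u_k}=\sigma_*$.

For $t\geq\bar T$, conditions (1) and (2) give
\[
\Gamma_k(t)\geq3\gamma t-3u_k-3T\geq(3\gamma-9/G)t\geq\gamma t .
\]
By (4), at least $\gamma t/2$ unmarked discrepancies of stage $k$ lie to the left of all marked ones. So there is no mark on the sites in $[1,\gamma t/2]$, and in particular none on site $1$.

We claim that from time $u_k$ on the two internal states agree and
\[
\eta^\circ\leq\eta\leq\eta^\circ+\text{(marked discrepancies of stage $k$)}.
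\]
This holds at time $u_k$, if we give $\eta^\circ$ the internal state $\sigma_*$, and the bulk clocks preserve it. Every reservoir ring after $u_k$ occurs after $\bar T$, when site $1$ carries no mark. At such a ring $\eta(1)=\eta^\circ(1)$, so the two processes make the same transition. Only unmarked labels are removed, and therefore only unmarked labels are created. This proves the claim, and (iii) follows.
\end{proof}

\begin{proposition}\label{P:mem}
Let $T\geq T_0$, where $T_0$ is large enough, and let $\tau\geq C_0T^{4/3}$. Consider two processes started at times $\leq0$ from deterministic states with $Y_0\leq\sqrt\tau$. With probability at least $1-C_p\tau^{-p}$, for all $t\geq\tau$ they have the same internal state and agree on $[1,\gamma t/4]$.

The constants $T_0$, $C_0$, $C_p$ depend on the reservoir only through $|S|$, $\gamma$ and the constants in Lemma \ref{L:cur}, except that $C_p$ also depends on a lower bound for $\PP(W)$.
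\end{proposition}

\begin{proof}
Let $L=\tau^{3/4}$ and $M=\lfloor\tau^{1/4}/4\rfloor$. For $C_0$ large we have $L\geq2\bar T$ and $\sqrt\tau\leq\gamma L/2$. For $0\leq i<M$, let $A_i$ be the event that both processes have $Y_1\leq\gamma L$ at time $2iL$. By Lemma \ref{L:jam}(a), $\PP(A_i^c)\leq C_pL^{-p}$.

Let $B_i$ be the event that both processes have $Y_2\leq T/2$ at time $(2i+1)L$, and that the events $E(L)$ of Lemma \ref{L:trial}, shifted to this time, occur for both of them. Then $B_i$ is determined by time $(2i+2)L$.

Condition on the past at time $2iL$, and suppose that $A_i$ occurs. By Lemma \ref{L:jam}(a), the first requirement in $B_i$ has probability at least $1/2$ if $T_0$ is large. By Lemma \ref{L:trial}(i), the second then has probability at least $\PP(W)/2$. Hence
\[
\PP(\text{no }B_i\text{ occurs})\leq(1-\PP(W)/4)^M+C_pML^{-p}.
\]
By Lemma \ref{L:trial}(ii), the probability that some $B_i$ occurs while one of its events $E(\infty)$ fails is at most $C_pML^{-p}$.

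Outside these events, both processes follow one and the same process started from the empty state, in the sense of Lemma \ref{L:trial}(iii). The relevant starting time $(2i+1)L$ is at most $\tau/2$, which gives the stated range of agreement. Since $p$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take $T=T_0$. Apply Proposition \ref{P:mem}, shifted in time, to $\omega^{(-m)}$ and $\omega^{(-m-1)}$ with $\tau=m/2$. By the Borel--Cantelli lemma, $\omega^{(-m)}$ stabilizes on every bounded space-time window as $m\to\infty$. The limit $(\omega_t)_{t\in\RR}$ follows the clocks, and $\omega_t$ is a function of the clocks up to time $t$. Applying the proposition to $\omega^{(-m)}$ and $\omega^{(r)}$ and letting $m\to\infty$, we get for all real $r$ and $\tau\geq C_0T^{4/3}$
\begin{equation}\label{cftp}
\PP\bigl(\omega_t\text{ and }\omega^{(r)}_t\text{ differ in }\sigma\text{ or on }[1,\gamma(t-r)/4]\text{ for some }t\geq r+\tau\bigr)\leq C_p\tau^{-p}.
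\end{equation}
So $\omega$ commutes with time shifts, and the law $\mu$ of $\omega_t$ is stationary. An initial state with $\limsup H_\eta(x)/x<1/2$ has $Y_0<\infty$, so convergence to $\mu$ also follows from Proposition \ref{P:mem}.

From now on $\omega$ denotes this stationary process, and $b(t)$ is extended to $t<0$ with $b(0)=0$. Let $X_i=b(i+1)-b(i)$. Let $\mathcal G_{i,m}$ be generated by the clocks in $(i-m,i+1]$, with $\mathcal G_{i,-1}$ trivial. Comparing $\omega$ with $\omega^{(i-m)}$ in \eqref{cftp} gives
\[
\|X_i-\EE(X_i\mid\mathcal G_{i,m})\|_p\leq C_p(1+m)^{-2}.
\]
The existence of $D$ and the invariance principle now follow from the theorem on functions of independent sequences \cite[Section 19]{Bi}. \qed

\medskip
We record one more consequence. Write $X_i-J=\sum_{m\geq0}\Delta_{i,m}$, where
\[
\Delta_{i,m}=\EE(X_i\mid\mathcal G_{i,m})-\EE(X_i\mid\mathcal G_{i,m-1}).
\]
For fixed $m$ these are reversed martingale differences in $i$. Burkholder's inequality gives $b(t)-Jt=O_*(1+|t|^{1/2})$. By stationarity and Lemma \ref{L:max},
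\begin{equation}\label{b-max}
\sup_{t\in\RR}\bigl(|b(t)-Jt|-\delta|t|\bigr)=O_*(1/\delta),\qquad0<\delta\leq1.
\end{equation}

\section{Scaling limits of the steady state}\label{sec:limits}

In this section $J>0$. By \eqref{h} we have $h(t,x)=Jt-\rho x-N(t,x)$. The law of $h(r+\cdot,\cdot)-h(r,0)$ does not depend on $r$.

\subsection{Moment bounds}

\begin{lemma}\label{L:prof}
For all small $\delta>0$ we have $\sup_{x\geq0}\bigl(|h(0,x)|-\delta x\bigr)=O_*(1/\delta)$.
\end{lemma}

\begin{proof}
Fix $t>0$. At time $-t$ start the processes $\eta^{\la}$ with $\la=\rho$ and $\la=\la_\pm=\rho\pm\delta/2$. Also start a half-line process $\omega'$ from $\sigma_*$ and the restriction of $\eta^\rho$. Let $N'$ and $b'$ be its height function and injection count.

The initial value of $Y_0$ for $\omega'$ has exponential tails. By Proposition \ref{P:mem} and \eqref{cftp}, the processes $\omega'$ and $\omega$ agree in $(\sigma,\eta(1))$ from time $-t+O_*(1)$ on. So on $[-t,0]$ the increments of $b'$ and $b$ differ by at most a single $O_*(1)$ variable.

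At time $-t$ the difference $d=N'-N^{\la_+}$ is nondecreasing in $x$. By Lemma \ref{L:comp}, $d(0,x)\geq\min_{-t\leq r\leq0}d(r,0)$. Hence for all $x\geq 0$,
\[
H_{\eta'_0}(x)-H_{\eta_0^{\la_+}}(x)\leq\sup_{-t\leq r\leq0}\Bigl[\bigl(b'(0)-b'(r)\bigr)-\bigl(N^{\la_+}(0,0)-N^{\la_+}(r,0)\bigr)\Bigr].
\]
Since $\rho<1/2$, we have $j(\la_+)\geq J+c\delta$. So the right side is $O_*(1/\delta)$ by \eqref{b-max} and \eqref{bern-max}. Another use of \eqref{bern-max} gives
\[
\sup_{x\ge0}\bigl[H_{\eta'_0}(x)-(\rho+\delta)x\bigr]=O_*(1/\delta),
\]
uniformly in $t$. Comparison with $N^{\la_-}$ gives the matching lower bound in the same way. Let $t\to\infty$ and apply Fatou's lemma.
\end{proof}

The next estimate says that the height is carried along the characteristic $x=vt$ with an error of KPZ size.

\begin{proposition}\label{P:char}
For $n\geq1$ we have $h(t_n,n)=O_*(n^{1/3})$.
\end{proposition}

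\begin{proof}
We may assume that $n$ is a large integer. Put $\delta=\alpha_n/\ell_n$, which is of order $n^{-1/3}$, and note that $(1-q)\delta^2t_n=\alpha_n/4$. Start the processes $N^\pm=N^{\rho\pm\delta}$ at time $0$, with configurations $\eta^-\leq\eta^+$. Let $K\geq0$ be the least number such that
\begin{equation}\label{K}
\begin{aligned}
N^+(0,x)-K&\leq N(0,x)\leq N^-(0,x)+K&&\text{for all }x\geq0,\\
N^-(t,0)-K&\leq b(t)\leq N^+(t,0)+K&&\text{for all }t\geq0.
\end{aligned}
\end{equation}
By Lemma \ref{L:prof}, \eqref{b-max} and \eqref{bern-max}, we have $K=O_*(\alpha_n)$.

Let $N^\wedge$ and $N^\vee$ be the ASEP height functions on $\ZZ$ started from $\min(N^-,N^+)$ and $\max(N^-,N^+)$. Initially they equal $N^+$ and $N^-$, respectively, on $x\geq0$. At all times $N^\wedge\leq N^\pm\leq N^\vee$. So \eqref{K} and Lemma \ref{L:comp} give
\begin{equation}\label{sand}
N^\wedge-K\leq N\leq N^\vee+K\qquad\text{for }t,x\geq0.
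\end{equation}
In the rest of the proof all functions are evaluated at time $t_n$. Put $\bar N=Jt_n-\rho n$. By \eqref{bern-mom},
\begin{equation}\label{Npm}
\EE N^\pm(n)=\bar N-\alpha_n/4,\qquad N^\pm(n)=\bar N+O_*(\alpha_n).
\end{equation}

\emph{Lower bound.} Label the discrepancies between $\eta^-$ and $\eta^+$ so that the labels $\geq1$ start on the sites $x\geq1$, and mark these labels. Then $\eta^\wedge$ consists of $\eta^-$ and the marked discrepancies. The label of the last discrepancy at or to the left of $n$ is $N^-(n)-N^+(n)$. The number of marks at or to the left of $n$ is $N^-(n)-N^\wedge(n)$. Therefore
\[
N^\wedge(n)\geq\min\{N^-(n),N^+(n)\}-\Xi,
\]
where $\Xi$ is the number of marked labels $\leq0$. By Lemma \ref{L:marks}, $\Xi=O_*(1)$. Now \eqref{Npm} gives $N^\wedge(n)\geq\bar N-O_*(\alpha_n)$.

\emph{Upper bound.} Let $N^==N^{\rho-2\delta}$, so that $\eta^=\leq\eta^-\leq\eta^\vee\leq\eta^+$. Label the discrepancies between $\eta^=$ and $\eta^\vee$ in the same way, and mark those that belong to $\eta^-$. Initially all labels $\geq1$ are marked. For every site $x$, the number of unmarked discrepancies to the right of $x$ is $N^\vee(x)-N^-(x)$.

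Take $u\geq2$, $w=\lceil u\ell_n\rceil$ and $y=n+w$. Suppose that $N^\vee(y)\neq N^-(y)$. Then the rightmost unmarked discrepancy is at a site $z>y$, and its label is
\[
N^=(z)-N^\vee(z)=N^=(z)-N^-(z)\geq N^=(y)-N^-(y)=:\Gamma .
\]
By \eqref{bern-mom},
\[
\EE\Gamma=\delta w-3\alpha_n/4\geq u\alpha_n/2,\qquad\Gamma-\EE\Gamma=O_*(\sqrt u\,\alpha_n).
\]
Markov's inequality and Lemma \ref{L:marks}(a) now give $\PP(N^\vee(y)\neq N^-(y))\leq C_pu^{-p}$ for every $p$.

If instead $N^\vee(y)=N^-(y)$, then
\[
N^\vee(n)\leq N^-(y)+\sum_{n<x\leq y}\eta^+(x).
\]
The right side has mean at most $\bar N+2\delta w$, and it differs from its mean by $O_*(\sqrt u\,\alpha_n)$. Hence $\PP(N^\vee(n)>\bar N+4u\alpha_n)\leq C_pu^{-p}$ for all $u\geq2$. Together with \eqref{sand} and the lower bound, this proves the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{T2}, \ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T2}]
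The law of large numbers follows from Lemma \ref{L:prof}. By Proposition \ref{P:char} and stationarity,
\begin{equation}\label{transport}
h(0,x)-h(-x/v,0)=O_*(x^{1/3}),\qquad x\geq1.
\end{equation}
Fix $A>0$. A union bound with $p>6$ shows that the maximum of the absolute value of the left side over integers $x\leq An$ is $o(\sqrt n)$ in probability. Finally,
\[
h(-x/v,0)=b(0)-b(-x/v)-Jx/v .
\]
By Theorem \ref{T1} and stationarity, this process converges under diffusive scaling to a Brownian motion of variance $D/v=\kappa\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The idea is to use the steady state near the boundary, on the scale $\ell_n$, as an initial condition for ASEP on $\ZZ$. By Theorem \ref{T2} this initial condition is Brownian with relative variance $\kappa$. We must show that later injections do not matter. Put $Z_n(y)=\alpha_n^{-1}h(t_n,n+\ell_ny)$.

\emph{Step 1: moving away from the boundary.} Fix $A>0$ and let $\bar n=n+A\ell_n$. By stationarity, $y\mapsto h(t_{\bar n},\bar n+\ell_ny)$ has the same law as
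\[
y\mapsto h(t_n,n+\ell_n(A+y))-h(-A\ell_n/v,0).
\]
By \eqref{transport}, the last term equals $h(0,A\ell_n)+o(\alpha_n)$ in probability. Also $\alpha_{\bar n}/\alpha_n\to1$ and $\ell_{\bar n}/\ell_n\to1$. So, up to an error that tends to zero in probability and to dilations that tend to the identity, $Z_{\bar n}$ has the law of
\[
Z_{n,A}(y)=\alpha_n^{-1}\bigl[h(t_n,n+\ell_n(A+y))-h(0,A\ell_n)\bigr].
\]
As $n\to\infty$, the parameter $\bar n$ runs through all large real numbers.

\emph{Step 2: comparison with processes on $\ZZ$.} Let $\delta$, $N^\pm$ and $K$ be as in \eqref{K}. Fix $k\geq1$ and let $K_n=\lceil k\alpha_n\rceil$, so that $\PP(K>K_n)\leq C/k$. Extend $N(0,\cdot)$ to $x<0$ by $\lceil-\rho x\rceil$. Let $U$ and $V$ be the ASEP height functions on $\ZZ$ with initial data
\[
U(0,\cdot)=\max\{N(0,\cdot),N^+(0,\cdot)+K_n\},\qquad V(0,\cdot)=\min\{N(0,\cdot),N^-(0,\cdot)-K_n\}.
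\]
These data are independent of the clocks after time $0$. On the event $K\leq K_n$ we have, for all $t\ge0$,
\[
V(t,0)\leq N^-(t,0)-K_n\leq b(t)\leq N^+(t,0)+K_n\leq U(t,0).
\]
By Lemma \ref{L:comp}, on this event $V\leq N\leq U$ for all $t,x\geq0$.

Center and rescale the initial data as in Theorem \ref{T:ACH}. By Theorem \ref{T2} and Donsker's theorem, those of $N$, $U$ and $V$ converge jointly to
\[
\begin{gathered}
f(z)=\sqrt{2\kappa}\,B(z)\mathbf 1\{z\geq0\},\\
f^U(z)=\min\{f(z),\sqrt2B'(z)+z-k\},\qquad f^V(z)=\max\{f(z),\sqrt2B'(z)-z+k\},
\end{gathered}
\]
where $B'$ is an independent two-sided Brownian motion. By Lemma \ref{L:prof} and \eqref{bern-max}, the rescaled data are bounded in absolute value by $C_n(1+|z|)$, with $(C_n)$ tight.

We may therefore use the Skorokhod representation along subsequences, condition on the initial data, and apply Theorem \ref{T:ACH}. It follows that, with probability at least $1-C/k$, the process $Z_{n,A}$ lies between two processes that converge jointly to
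\[
Z^\bullet_A(y)=\sup_{z\in\RR}\bigl[f^\bullet(z)-f(A)+\cL(z,0;A+y,1)\bigr],\qquad\bullet\in\{U,V\}.
\]

\emph{Step 3: letting $A\to\infty$.} Almost surely $f^U$ and $f^V$ grow at most linearly, and both equal $f$ on some half-line $[z_0,\infty)$. The law of $\cL$ is invariant under spatial translations. Moreover, for $y$ in a compact set,
\[
\cL(z,0;y,1)\leq-(z-y)^2+C(1+|z|)
\]
with an almost surely finite $C$; see \cite[Corollary 10.7]{DOV}. So the supremum over $z\leq A/2$ tends to $-\infty$ in probability as $A\to\infty$, locally uniformly in $y$.

On the event $z_0\leq A/2$, the supremum over $z>A/2$ is the same for $U$ and $V$, and equals the one formed with $f$. The latter has the law of
\[
\sup_{z>-A/2}\bigl[\sqrt{2\kappa}\,B(z)+\cL(z,0;y,1)\bigr].
\]
Hence $(Z_A^U,Z_A^V)\Rightarrow(\fh_\kappa,\fh_\kappa)$. Letting $n\to\infty$, then $A\to\infty$, and then $k\to\infty$, we obtain $Z_n\Rightarrow\fh_\kappa$.

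\emph{Step 4: moments.} For $x=n+\ell_ny$ with $y$ fixed, Proposition \ref{P:char} gives
\[
h(t_n,x)=h(-\ell_ny/v,0)+O_*(n^{1/3}).
\]
The first term on the right is $O_*(\ell_n^{1/2})$. So $Z_n(y)=O_*(1)$, and the moments converge. The last assertion of the theorem holds because $\omega_{t_n}$ has law $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Since $\EE b(t)=Jt$, the sum in \eqref{profile} equals $\EE h(t_n,n)$. So \eqref{profile} follows from Theorem \ref{T3}.

Consider the reservoir with one internal state that fills site $1$ at rate $(1-q)\la$ and never empties it. The Bernoulli measure $\nu_\la$ is stationary for it. Indeed, the adjoint with respect to $\nu_\la$ of the bulk generator maps the constant $1$ to $(1-q)(\la-\eta(1))$, and the adjoint of the reservoir generator maps it to $(1-q)(\eta(1)-\la)$. For $\la<1/4$, Assumption \ref{A} holds. Then $\mu=\nu_\la$, and $\kappa=1$ by Theorem \ref{T2}. Now \eqref{profile} gives $m(1)=0$.

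The function $s\mapsto m(s^2)$ on $[0,\infty)$ is the expectation of a supremum of affine functions, so it is convex. Let $z_*$ maximize $\cL(\cdot,0;0,1)$. Restrict the supremum defining $\fh_1(0)$ to the two points $z_*$ and $z_*+1$, and average over $B$. This gives $m(1)>m(0)$, so $m(0)<0$. By convexity, $m(s^2)\leq(1-s)m(0)<0$ for $s<1$, and $m(s^2)\geq(s-1)|m(0)|>0$ for $s>1$.
\end{proof}

\section{Slow reservoirs}\label{sec:slow}

In this section we prove Theorem \ref{T5}. Here $\Lambda$ is the sum of the rates $R$, and all constants are independent of $\eps$.

The number of injections is at most the number of reservoir rings, which form a Poisson process of rate $\eps\Lambda$. For small $\eps$ this gives ($A_2$). It also gives Lemma \ref{L:cur}, with $\gamma=J_*/7$ and uniform constants. Take $T=1/\eps$ in Proposition \ref{P:mem}. Then $\PP(W)$ does not depend on $\eps$, so \eqref{cftp} holds with uniform constants for $\tau\geq C_0\eps^{-4/3}$.

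The process $\eta$ is dominated by the one in which every reservoir ring fills site $1$. As in the proof of Theorem \ref{T4}, the latter preserves $\nu_\la$ with $\la=\eps\Lambda/(1-q)$. Therefore
\begin{equation}\label{occ}
\mu(\eta(1)=1)\leq C\eps .
\end{equation}

By ($A_1$) the free reservoir has a unique stationary law $\pi$, and there is $g:S\to\RR$ such that
\[
\sum_{\sigma',a}R(\sigma,0;\sigma',a)\bigl(a+g(\sigma')-g(\sigma)\bigr)=\bar J\qquad\text{for all }\sigma\in S.
\]
The usual martingale argument for finite chains gives
\[
\bar D=\sum_{\sigma,\sigma',a}\pi(\sigma)R(\sigma,0;\sigma',a)\bigl(a+g(\sigma')-g(\sigma)\bigr)^2 .
\]

Now return to the stationary process with rates $\eps R$. By Dynkin's formula,
\begin{equation}\label{dynkin}
b(t)+g(\sigma_t)-g(\sigma_0)=\eps\bar Jt+\eps\int_0^t\eta_u(1)\varphi(\sigma_u)\,du+M_t,
\end{equation}
where $\varphi$ is a function on $S$ that does not depend on $\eps$, and $M$ is a martingale. By \eqref{occ}, the current is $J=\eps\bar J+O(\eps^2)$, which is positive for small $\eps$.

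Stationarity and \eqref{occ} show that the law of $\sigma$ under $\mu$ solves the balance equations of the free reservoir up to $O(\eps)$. So this law is $\pi+O(\eps)$, and
\[
\EE M_t^2=\bigl(\eps\bar D+O(\eps^2)\bigr)t .
\]

It remains to bound the variance of the integral in \eqref{dynkin}. Let $F(\omega)=\eta(1)\varphi(\sigma)$. By \eqref{occ}, the covariance of $F(\omega_0)$ and $F(\omega_u)$ is $O(\eps)$ for every $u$. Since $\omega^{(0)}_u$ is independent of $\omega_0$, \eqref{cftp} shows that it is also $O(u^{-2})$ for $u\geq C_0\eps^{-4/3}$. Hence
\[
\operatorname{Var}\Bigl(\eps\int_0^tF(\omega_u)\,du\Bigr)\leq C\eps^{5/3}t .
\]
The triangle inequality in $L^2$ applied to \eqref{dynkin} gives $D=\eps\bar D+o(\eps)$. Finally $\rho\to0$, so $\kappa_\eps=D/(J(1-2\rho))\to\bar D/\bar J$. \qed

\section{Auxiliary results on ASEP}\label{sec:aux}

\subsection{Comparison of height functions}

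\begin{lemma}\label{L:comp}
Let $N$ and $N'$ be height functions on $x\geq0$ that follow \eqref{update} at every $x\geq1$, with the same clocks. Suppose that $N\leq N'$ at the initial time.
\begin{enumerate}
\item[(a)] If $N(t,0)\leq N'(t,0)$ up to time $t_1$, then $N\leq N'$ up to time $t_1$.
\item[(b)] If site $1$ is always occupied in $N'$, then $N\leq N'$ at all times.
\end{enumerate}
On $\ZZ$, the order of height functions is always preserved.
\end{lemma}

\begin{proof}
Both maps in \eqref{update} are increasing. On a bounded time interval the lattice splits into finite blocks separated by bonds whose clocks do not ring, so we can argue by induction over the rings. In case (b), the inequality at $x=1$ implies the one at $x=0$, since $N(t,0)\leq N(t,1)+1\leq N'(t,1)+1=N'(t,0)$.
\end{proof}

The maps \eqref{update} commute with adding constants. We may therefore apply the lemma after adding a constant to either function, and this constant may be random.

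\subsection{Marked discrepancies}\label{sec:marks}
Let $\eta\leq\xi$ be two processes that follow the same bulk clocks. A site where they differ is a \emph{discrepancy}. The bulk clocks move discrepancies without changing their order, so we may label them by consecutive integers from left to right. On the half-line the leftmost label may in addition be created or removed at site $1$, by a refill of $\xi$ or by a reservoir transition of $\eta$.

Give each integer label a state, marked or unmarked. When a clock rings on a bond whose two sites carry the labels $i$ and $i+1$, the marks on $i$ and $i+1$ move as exclusion particles would. Labels that are not present keep their states. Then the configuration formed by $\eta$ and the marked discrepancies follows the bulk clocks as well. The next lemma is a form of the argument in \cite{BS}.

\begin{lemma}\label{L:marks}
Suppose that at time $0$ all labels $\geq1$ are marked, and that the initial marks are independent of the later clocks. The following bounds hold conditionally on the trajectories of $\eta$ and $\xi$ and on the reservoir clocks, with constants that depend only on $q$.
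\begin{enumerate}
\item[(a)] The probability that some label $>k$ is unmarked at time $t$ is at most $Ce^{-ck}$.
\item[(b)] Suppose also that all labels $\leq0$ are initially unmarked. The probability that some label $\leq-k$ is marked at time $t$ is at most $Ce^{-ck}$. The probability that this happens at some time in $[0,t]$ is at most $C(1+t)e^{-ck}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A ring on a bond that joins two discrepancies changes neither $\eta$ nor $\xi$. So, conditionally, the marks perform an ASEP on $\ZZ$ in which each bond is switched off during a deterministic set of times. If $q=0$ the claims are immediate.

If $q>0$, the product measure that marks $i$ with probability $1/(1+q^i)$ is reversible for each bond separately. It is therefore preserved by this dynamics. Under this measure, all labels $\geq1$ are marked with probability $\prod_{i\geq1}(1+q^i)^{-1}>0$. In case (b), monotonicity then shows that a label $i\leq0$ is marked at time $t$ with probability at most $Cq^{|i|}$. Summing over $i$ gives the first bound in (b). The second follows by bounding the expected number of jumps of a mark from $-k+1$ to $-k$.

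For (a), use instead the event that all labels $\leq0$ are unmarked, which also has positive probability. It shows that a label $i\geq1$ is unmarked at time $t$ with probability at most $Cq^i$.
\end{proof}

\subsection{Bounds for the stationary process on $\ZZ$}

\begin{lemma}\label{L:max}
Suppose that $X(k)-X(l)=O_*(|k-l|^{1/2})$ for integers $k,l\geq0$, and that the oscillation of $X$ on each $[k,k+1]$ is $O_*(1)$. Then
\[
\sup_{t\geq0}\bigl(|X(t)-X(0)|-\delta t\bigr)=O_*(1/\delta),\qquad0<\delta\leq1 .
\]
\end{lemma}

\begin{proof}
M\'oricz's inequality \cite{Mo} gives $\sup_{t\leq r}|X(t)-X(0)|=O_*(\sqrt r)$ for $r\geq1$. Let $u\geq1$. If the supremum in the lemma exceeds $u/\delta$, then for some $i\geq0$ the supremum of $|X(t)-X(0)|$ over $t\leq2^{i+1}u/\delta^2$ exceeds $2^iu/\delta$. This has probability at most $C_p\sum_i(2^iu)^{-p/2}$.
\end{proof}

We use the following estimate of Landon and Sosoe \cite[Section 2]{LS}; for $q=0$ see also \cite{EJS}. Uniformly for $\la$ in compact subsets of $(0,1)$, and for $t\geq1$, $x=\lfloor j'(\la)t\rfloor$ and $1\leq u\leq t^{2/3}$,
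\[
\PP\bigl(|N^\la(t,x)-\EE N^\la(t,x)|>ut^{1/3}\bigr)\leq Ce^{-cu^{3/2}} .
\]
Larger deviations are controlled by the number of rings on a single bond. At a fixed time, the spatial increments of $N^\la$ are sums of independent Bernoulli variables. Hence, for all $t\geq0$ and $x\in\ZZ$,
\begin{equation}\label{bern-mom}
\EE N^\la(t,x)=j(\la)t-\la x,\qquad N^\la(t,x)-\EE N^\la(t,x)=O_*\bigl(1+t^{1/3}+|x-j'(\la)t|^{1/2}\bigr).
\end{equation}
By stationarity and Lemma \ref{L:max}, for $0<\delta\leq1$,
\begin{equation}\label{bern-max}
\sup_{t\geq0}\bigl(|N^\la(t,0)-j(\la)t|-\delta t\bigr)=O_*(1/\delta),\qquad
\sup_{x\in\ZZ}\bigl(|N^\la(0,x)+\la x|-\delta|x|\bigr)=O_*(1/\delta).
\end{equation}
The first bound also holds for the current counted backwards from any fixed time. The second also holds for the spatial increments at any fixed time.

\subsection{Convergence to the KPZ fixed point on $\ZZ$}
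The following is a special case of the main theorem of \cite{ACH}, written in the normalization \eqref{scales}.

\begin{theorem}[Aggarwal, Corwin and Hegde]\label{T:ACH}
Fix $q\in[0,1)$ and $\rho\in(0,1/2)$. For $i=1,2$, let $N_n^i$ be ASEP height functions on $\ZZ$ with deterministic initial data and common clocks. Put $h_n^i(t,x)=j(\rho)t-\rho x-N^i_n(t,x)$. Suppose that $\alpha_n^{-1}h_n^i(0,\ell_nz)$ is bounded in absolute value by $C(1+|z|)$, and converges locally uniformly to a continuous function $f^i$. Then, jointly in $i$,
\[
\alpha_n^{-1}h^i_n(t_n,n+\ell_ny)\Rightarrow\sup_{z\in\RR}\bigl[f^i(z)+\cL(z,0;y,1)\bigr].
\]
\end{theorem}

\end{document}
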